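\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\TV}{\subseteq_{TV}}

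\begin{document}

\title[The main gap for uncountable theories]{The main gap for uncountable theories without trivial types in groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC a Main Gap theorem for the class of all models of a complete first order theory $T$ of any cardinality, provided that no type of an element of a definable group is nonorthogonal to a trivial regular type. Either $T$ has $2^\lambda$ models in every large $\lambda$, or it has at most $\beth_{\delta+\delta}(\aleph_0+|\alpha|)$ models in each $\aleph_\alpha$, where $\delta=(2^{|T|})^+$. The theorem applies when:
\begin{enumerate}
\item $T$ is one-based;
\item $T$ interprets no group of infinite $U$-rank;
\item $T$ has no trivial regular types.
\end{enumerate}
No bound is placed on the rank or the depth of $T$. Prime models over independent pairs are replaced by locally atomic models and a cancellation theorem.
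\end{abstract}
\maketitle

\section*{Introduction}

The aim of this paper is to count the models of a first order theory whose language is uncountable. We write $I(\lambda,T)$ for the number of isomorphism types of models of $T$ of size $\lambda$.

Shelah's Main Gap Theorem \cite{Shc} says that, for $T$ complete and countable, either $I(\lambda,T)=2^\lambda$ for all uncountable $\lambda$, or $I(\aleph_\alpha,T)$ is bounded by a fixed iterated exponential of $\aleph_0+|\alpha|$. Much of the proof works in any language. Theories that are unsuperstable, have DOP, or are deep have many models. This gives the main gap for $\aleph_\epsilon$-saturated models and for totally transcendental theories \cite{Sh131}, \cite{HaMa}. Hart, Pillay and Starchenko \cite{HPS} treated the sufficiently saturated models of one-based theories. Uncountable theories categorical above $|T|$ were analysed by Shelah \cite{Shc} and Laskowski \cite{Las}. For the class of all models of an uncountable theory, the following is open; see \cite[\S4]{Sh702}.

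\begin{conjecture}[Shelah]
For every complete theory $T$, either $I(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$, or there is an ordinal $\gamma$ such that $I(\aleph_\alpha,T)\leq\beth_\gamma(\aleph_0+|\alpha|)$ for all $\alpha$.
\end{conjecture}

The closest earlier work is that of Shelah and Buechler \cite{ShBu}. They showed that every model of a superstable NDOP theory, in any language, is minimal over an independent tree of small submodels. The tree need not determine the model. For countable $T$ this is the point where NOTOP supplies prime models, by arguments that use the countability of the language.

We prove the conjecture under the following hypothesis on a superstable theory $T$. Groups are definable in $T^{eq}$, with parameters.
\begin{itemize}
\item[$(*)$] No stationary type of an element of a definable group is nonorthogonal to a trivial regular type.
\end{itemize}

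\begin{maintheorem}
Let $T$ be a complete theory which, if superstable, satisfies $(*)$. Let $\delta=(2^{|T|})^+$. Either $I(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$, or
\[
I(\aleph_\alpha,T)\leq\beth_{\delta+\delta}(\aleph_0+|\alpha|)\quad\text{for all }\alpha .
\]
\end{maintheorem}

This settles the conjecture for the classes (1)--(3) of the abstract. The second class contains all trivial theories and all theories of finite rank. We do not prove the conjecture in full. What remains is the case of a superstable theory that interprets a group of infinite rank containing a trivial regular type. We also give no explicit value for ``sufficiently large''.

Our dividing line is a weak form of uniqueness. Two locally atomic models over an independent pair $M_1,M_2$ should be comparable once one of them has been enlarged by many independent copies of $M_1$ and $M_2$. This form is chosen so that its failure codes linear orders. The work is then on the structure side, where the added copies have to be cancelled. Copies governed by trivial types are discarded using $(*)$. The others are pushed back into the model by an iteration of length $\omega$, along which ranks decrease. For this the model must already contain many such copies, and we arrange that by a change of basis in the nontrivial geometries.

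Section 1 constructs locally atomic models over independent trees, using definable homogeneous spaces. Section 2 introduces weak uniqueness and proves the nonstructure theorem (Theorem \ref{many}). Section 3 contains the cancellation theorem (Theorem \ref{cancel}). In Section 4 we count extensions generated by nontrivial types. In Section 5 we derive the main gap (Theorem \ref{maingap}) and check $(*)$ in the examples.

\section{Locally atomic models}

We work in a monster model $\C$ of $T^{eq}$. Models are elementary submodels of $\C$, and embeddings are elementary. The letters $a,b,c,d,e$ denote finite tuples. We write $\rk$ for Shelah's continuous rank $R^\infty$, and $A\ind_CB$ for nonforking. An \emph{a-model} is an $\aleph_\epsilon$-saturated model. We use forking, weight and domination as in \cite{Shc} or \cite{Pi}. Put $\mu=2^{|T|}$.

\begin{fact}[{\cite[VIII \S2, X \S\S2, 5]{Shc}}]\label{known}
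If $T$ is unsuperstable, has DOP, or is deep, then $I(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$.
\end{fact}

\begin{convention}
Until Theorem \ref{maingap}, $T$ is superstable, has NDOP, and is shallow.
\end{convention}

An \emph{independent tree} is an increasing family of models $M_\eta$, indexed by a tree of finite sequences, such that for each $\eta$ other than the root, the nodes extending $\eta$ are together independent from the remaining nodes over $M_{\eta^-}$. Here $\eta^-$ is the predecessor of $\eta$.

\begin{fact}[{\cite[V \S3, X \S\S1, 3, 7]{Shc}}]\label{reg}\hfill
\begin{enumerate}
\item If a stationary type is nonorthogonal to $q$ and all its forking extensions are orthogonal to $q$, then it is regular.
\item A regular type nonorthogonal to an a-model $M$ is nonorthogonal to a regular type over $M$ of the same rank.
\item If $N$ is a-prime over an independent tree of a-models, then every nonalgebraic type over $N$ is nonorthogonal to some node.
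\item Nontrivial regular types have depth $0$.
\end{enumerate}
\end{fact}

The next notion goes back to Lachlan \cite{La}.

\begin{definition}
The type $\tp(c/A)$ is \emph{$\ell$-isolated} if, for each $\varphi(x,y)$, it contains a formula implying its $\varphi$-part. A set is \emph{$\ell$-atomic over $A$} if each of its finite tuples has an $\ell$-isolated type over $A$. A \emph{model} $\ell$-atomic over $A$ is understood to contain $A$. We write $A\TV B$ if $A\subseteq B$ and every formula over $A$ with a solution in $B$ has one in $A$.
\end{definition}

The following properties are standard, and we often use them without mention.

\begin{fact}[{\cite[IV \S3, XII \S2]{Shc}}]\label{atomic}\hfill
\begin{enumerate}
\item If $B$ is $\ell$-atomic over $A$, and $C$ over $AB$, then $BC$ is $\ell$-atomic over $A$.
\item If $A\TV B$ and $C$ is $\ell$-atomic over $A$, then $C$ is $\ell$-atomic over $B$, by the same formulas. Moreover $\tp(C/A)\vdash\tp(C/B)$ and $AC\TV BC$.
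\item If $M\subseteq A$ is a model and $A\ind_MD$, then $A\TV AD$. So if $C$ is $\ell$-atomic over $A$, then $A$ dominates $AC$ over $M$.
\item If the sets $A_i\supseteq M$ are independent over the model $M$, and $C_i$ is $\ell$-atomic over $A_i$, then the sets $A_iC_i$ are independent over $M$, and $\bigcup C_i$ is $\ell$-atomic over $\bigcup A_i$.
\end{enumerate}
\end{fact}

In an uncountable language $\ell$-isolated types need not be dense. We will find enough of them over the following sets.

\begin{definition}
A tuple is \emph{flat over $M$} if its type over $M$ has weight one and is nonorthogonal to a nontrivial regular type. A \emph{skeleton} is either the union of an independent tree of models, or a set $M\cup I$, where $I$ is an independent set of flat tuples over the model $M$.
\end{definition}

\begin{lemma}\label{sat}
Let $A$ be a skeleton. There are a set $B$, a family $\M$ of a-models contained in $B$, and a $|T|^+$-saturated model $N^*\supseteq B$ such that:
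\begin{enumerate}
\item $A\TV B$;
\item $B$ dominates $N^*$ over each member of $\M$;
\item every nonalgebraic type over $N^*$ is nonorthogonal to a member of $\M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $A$ is the union of a tree $\langle M_\eta\rangle$. Expand a model containing $A$ by a predicate for each node, and take a $|T|^+$-saturated elementary extension. Let $\M=\{M^*_\eta\}$ consist of the new interpretations of the predicates, and let $B$ be their union. Then (1) holds by elementarity. Independence over a model is finite satisfiability, which for finitely many nodes is expressed by first order sentences. So the new tree is independent.

If $A=M\cup I$, take a $|T|^+$-saturated $M^*\supseteq M$ with $M^*\ind_MI$. Put $\M=\{M^*\}$ and $B=M^*\cup I$.

In both cases let $N^*$ be a-prime over $B$, so that (2) holds. Fact \ref{reg}(3) gives (3) in the first case. In the second case it does so together with Fact \ref{reg}(4). Finally, each regular type over $N^*$ is nonorthogonal to a regular type over a member of $\M$. So it has dimension greater than $|T|$ in the a-model $N^*$, and therefore $N^*$ is $|T|^+$-saturated.
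\end{proof}

\begin{lemma}\label{Q}
Let $B,\M,N^*$ be as above, let $C\supseteq B$, and let $c\notin\acl(C)$. Assume that $B$ dominates $Cc$ over each member of $\M$, and that the type over $B$ of each finite tuple of $C$ is realized in $N^*$. Then there are $M^*\in\M$, a type $r\in S(M^*)$ nonorthogonal to $\stp(c/C)$, and a formula $Q\in r$ such that $c\ind_CQ(\C)$.
\end{lemma}

\begin{proof}
Let $q=\stp(c/C)$. Among the stationary types nonorthogonal to $q$, choose $r_0$ of least rank $\beta$. It is regular. The type $q$ is based on the algebraic closure of a finite tuple of $C$. After moving $N^*$ over $B$, this tuple lies in $N^*$. Thus $r_0$ is nonorthogonal to a regular type over $N^*$, and hence to some $M^*\in\M$. By Fact \ref{reg}(2), some $r\in S(M^*)$ of rank $\beta$ is nonorthogonal to $q$. Choose $Q\in r$ of rank $\beta$.

Let $e$ be a tuple from $Q$. Go through its coordinates, and keep those that have rank $\beta$ over $C$ and the coordinates already kept. This gives a subtuple $e'$ with $e'\ind_{M^*}C$. By domination $e'\ind_{M^*}Cc$, so $c\ind_Ce'$. The other coordinates have rank less than $\beta$ over $Ce'$, and $q$ is orthogonal to all types of such rank. Adding them one at a time, we get $c\ind_Ce$.
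\end{proof}

A \emph{homogeneous space} is a set with a transitive group action. We need the following results of stable group theory; see \cite{Hr} and \cite[Ch.~1 \S6, Ch.~7 \S4]{Pi}.

\begin{fact}\label{groups}
Let $C=\acl(C)$, and let $Q$ be a formula over $C$.
\begin{enumerate}
\item If $\tp(c/C)$ is nonorthogonal to a type containing $Q$, there is $d\in\dcl(Cc)\setminus C$ whose type over $C$ is $Q$-internal.
\item In a definable homogeneous space $X$, the types of rank $\rk(X)$ are generic. If a definable subset lies in a generic type, finitely many of its translates cover $X$. For each $\varphi$, the generic types have only finitely many $\varphi$-parts.
\item If $p=\tp(d/C)$ is $Q$-internal and $d\ind_CQ(\C)$, then $p$ is a generic type of a $C$-definable homogeneous space.
\end{enumerate}
\end{fact}

We recall why (3) holds. The binding group of $p$ over $Q$ is type-definable over $C$. It acts transitively on $p(\C)$, since $p$ has only one extension to $C\cup Q(\C)$. By compactness and stability, it is a directed intersection of $C$-definable groups $G_i$ to which the action extends. The orbits $G_id$ are $C$-definable and their intersection is $p(\C)$, so one of them has the same rank as $p$.

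Stable groups were used to obtain isolation over a decomposition of a model in \cite[\S6]{ShBu}. We need a version for arbitrary skeletons, and we need to keep track of the group.

\begin{theorem}\label{space}
Let $A$ be a skeleton, and let $D=\acl(D)\supseteq A$ be $\ell$-atomic over $A$. If $D$ is not a model, there are a $D$-definable homogeneous space $X$ and a nonempty $D$-definable $Y\subseteq X$ such that $Y$ has no point in $D$, and every element of $Y$ has an $\ell$-isolated type over $D$.
\end{theorem}

\begin{proof}
Let $\psi(x,a)$ be a consistent formula over $D$ with no solution in $D$, of least rank $\beta$. Call $Y$ \emph{special over $E\supseteq D$} if, with all data definable over $E$:
\begin{itemize}
\item $Y$ is a subset of a homogeneous space $X$, and finitely many translates of $Y$ cover $X$;
\item $Y$ is contained in the image of $\psi(\C,a)$ under a function.
\end{itemize}
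Then $\rk(X)=\rk(Y)\leq\beta$. Being special is witnessed by one formula over $D$, satisfied by the parameters.

Suppose some $Y$ special over $D$ has no point in $D$. Each type over $D$ containing $Y$ has rank at least $\beta$, so it is generic in $X$. These types therefore have finitely many $\varphi$-parts for each $\varphi$. Hence they are $\ell$-isolated, and we are done. So assume that every set special over $D$ has a point in $D$. We will solve $\psi(x,a)$ in $D$.

Take $B,\M,N^*$ from Lemma \ref{sat}. The type $\tp(a/B)$ is implied by $|T|$ formulas, so we may assume $a\in N^*$. Put $C_0=\acl(Ba)$. We may also assume $N^*\ind_{C_0}D$. Pick $c\in\psi(N^*,a)$. As long as $c\notin C_i$, Lemma \ref{Q} and Fact \ref{groups} give $d_i\in\dcl(C_ic)\setminus C_i$ which is generic over $C_i$ in a $C_i$-definable homogeneous space $X_i$. Put $C_{i+1}=\acl(C_id_i)\subseteq N^*$. The type of $c$ forks at each step, so $c\in C_n$ for some $n$.

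We show by induction that $D\TV DC_i$. Since $D$ is algebraically closed, $D\TV E$ always implies $D\TV\acl(E)$. So the case $i=0$ follows from Fact \ref{atomic}(2), and at the next step it is enough to prove $D\TV DC_id_i$. Suppose $\models\varphi(b,d_i)$, where $b\in C_i$ and $\varphi$ is over $D$. Write $d_i=f(c)$, with $f$ definable over $C_i$. As $d_i\ind_{C_i}D$, the element $d_i$ is generic over $DC_i$. Hence
\[
\{y\in X_i : \varphi(b,y)\wedge\exists x\,(\psi(x,a)\wedge f(x)=y)\}
\]
is special over $DC_i$. By the induction hypothesis we can replace its parameters by elements of $D$ and keep it special. The resulting set has a point in $D$, which gives a solution of $\varphi$ in $D$.

So $D\TV DC_n$. As $c\in C_n$, the formula $\psi(x,a)$ has a solution in $D$, a contradiction.
\end{proof}

\begin{corollary}[Existence]\label{exist}
Let $A$ be a skeleton, let $N$ be a model, and let $A\subseteq D\subseteq N$ with $D$ $\ell$-atomic over $A$. Then some submodel of $N$ containing $D$ is $\ell$-atomic over $A$.
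\end{corollary}

\begin{proof}
Take a maximal subset of $N$ that contains $D$ and is $\ell$-atomic over $A$. It is algebraically closed. If it were not a model, we could add to it a point of $Y(N)$, with $Y$ as in Theorem \ref{space}.
\end{proof}

\begin{lemma}[Minimality]\label{min}
Let $A$ be a skeleton contained in the model $N$.
\begin{enumerate}
\item If $N$ is $\ell$-atomic over $A$, then no proper submodel of $N$ contains $A$.
\item If $A=M\cup I$ is of the second kind and $I$ dominates $N$ over $M$, then $N$ is $\ell$-atomic over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases it is enough to show that a submodel $M'\prec N$ which is $\ell$-atomic over $A$ equals $N$. Suppose $c\in N\setminus M'$.

Apply Lemma \ref{sat}; in case (2) take $M^*\ind_MN$. Then $N\ind_AB$, and $B$ dominates $NB$ over each member of $\M$. Put $C=M'B$. The type $q=\tp(c/C)$ does not fork over $M'$. Lemma \ref{Q} gives $r$ and $Q\in r$ with $q\not\perp r$ and $c\ind_CQ(\C)$.

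Some finite Morley powers of $q$ and $r|C$ are not almost orthogonal. So there are a tuple $d$ from $Q$ and a Morley sequence $ec$ of $q$ such that $c$ forks with $d$ over $Ce$. Choose $\chi$ and $b\in C$ with
\[
\models\chi(c,d,e,b)\wedge\neg\chi^*(d,e,b),
\]
where $\chi^*$ is the $\chi$-definition of $q$, a formula over $M'$. The type $\tp(e/Cc)$ is finitely satisfiable in $M'$. Hence the displayed formula also holds for some $e'\in M'$ and some tuple $d'$ from $Q$. Then $c$ forks with $d'$ over $C$, a contradiction.
\end{proof}

In particular, a model $\ell$-atomic over a skeleton $A$ has size at most $|A|+|T|$. Existence and minimality together give:

\begin{corollary}\label{refine}
If $N$ is $\ell$-atomic over a skeleton $A$, then it is $\ell$-atomic over every skeleton $A'$ with $A\subseteq A'\subseteq N$.
\end{corollary}

\section{Amalgams and the order property}

\begin{definition}
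An \emph{amalgam} of an independent family of models over $M$ is a model $\ell$-atomic over the union of $M$ and the family. A \emph{copy} of $U\supseteq M$ over $M$ is the image of $U$ under an embedding fixing $M$.
\end{definition}

Suppose that $U$ has $\kappa$ independent copies over $M$ in $N$, and that $\kappa>|A|+|T|$. By local character, $\kappa$ of these copies form, together with $A$, an independent family over $M$.

Any amalgam $N$ of $\langle U_i\mid i<\zeta\rangle$ over $M$ can be \emph{resolved}. That is, there is a continuous chain $\langle N_i\mid i\leq\zeta\rangle$ from $M$ to $N$ in which $N_{i+1}$ is an amalgam of $N_i$ and $U_i$. Indeed, build the chain inside $N$ by existence. Each $N_i$ is an amalgam of $\langle U_j\mid j<i\rangle$ by Fact \ref{atomic}, and $N_\zeta=N$ by minimality.

\begin{definition}
Let $\U$ be a set of models containing $M_0$, and let $S\supseteq M_0$ be a model. A \emph{$\U$-extension} of $S$ is an amalgam over $M_0$ of an independent family consisting of $S$ and copies of members of $\U$. We write $S\leq_\U S'$.
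\end{definition}

\begin{lemma}\label{ext}\hfill
\begin{enumerate}
\item The relation $\leq_\U$ is transitive, and the union of a continuous $\leq_\U$-chain is a $\U$-extension of its first member.
\item If $S\leq_\U S'$ and $S\prec K$, then $S'$ embeds over $S$ into a $\U$-extension of $K$.
\item If $M_0\leq_\U V$, then every $(\U\cup\{V\})$-extension is a $\U$-extension.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from Fact \ref{atomic}(1),(4). For (2), move $S'$ so that $S'\ind_SK$, and let $K'$ be an amalgam of $S'$ and $K$ over $S$. The copies that witness $S\leq_\U S'$ also witness $K\leq_\U K'$, by the same fact.
\end{proof}

Here is the dividing line.

\begin{definition}
$T$ has \emph{weak uniqueness} if, whenever $P$ and $P'$ are amalgams of $M_1$ and $M_2$ over $M_0$, the model $P$ embeds over $M_1\cup M_2$ into an $\{M_1,M_2\}$-extension of $P'$.
\end{definition}

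The next proof follows Shelah's argument for stable systems \cite[XII \S2]{Shc}.

\begin{lemma}\label{grid}
Let $\langle V_x\mid x\in Z\rangle$ be independent models over $M_0$. For each edge $s=\{x,y\}$ of a graph on $Z$, let $P_s$ be an amalgam of $V_x$ and $V_y$. Then $\bigcup_sP_s$ is $\ell$-atomic over $\bigcup_xV_x$.
\end{lemma}

\begin{proof}
We may assume that there are finitely many edges. Put $P_\emptyset=M_0$ and $P_{\{x\}}=V_x$. By induction on the number of edges, we prove the lemma together with the following statement.
\begin{itemize}
\item[$(\dagger)$] Let $W\subseteq Z$. A formula satisfied by tuples $c_s\in P_s$ is also satisfied by tuples $c'_s\in P_{s\cap W}$, with $c'_s=c_s$ whenever $s\subseteq W$.
\end{itemize}
With no edges, this is finite satisfiability in $M_0$.

Now add an edge $s=\{x,y\}$, and let $E$ be the union of the earlier models. By $(\dagger)$ for $W=s$, we have $V_xV_y\TV E$. So $P_s$ is $\ell$-atomic over $E$, which gives the lemma. To prove $(\dagger)$, suppose $\models\varphi(d,c)$, with $d\in P_s$ and $c\in E$. There is $\psi(z,b)\in\tp(d/V_xV_y)$ such that
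\[
\models\exists z\,\psi(z,b)\wedge\forall z\,(\psi(z,b)\rightarrow\varphi(z,c)).
\]
Apply the induction hypothesis to this formula, obtaining $b'$ and $c'$. If $s\subseteq W$, then $b'=b$ and we keep $d$. Otherwise $b'$ lies in the model $P_{s\cap W}$, and we solve $\psi(z,b')$ there.
\end{proof}

We use Shelah's theorem on the order property for long tuples. The form below, for two contradictory formulas in larger vocabularies, is in \cite[\S3]{ShE59}; Theorem 0.1 of that paper is derived from it.

\begin{fact}\label{order}
Let $\chi\geq|T|$. Let $\varphi_1(\bar x,\bar y)$ and $\varphi_2(\bar x,\bar y)$ be formulas of $L_{\chi^+,\omega}$, with $\bar x,\bar y$ of length $\chi$, in two vocabularies whose intersection is that of $T$. Assume that $T\cup\{\varphi_1,\varphi_2\}$ has no model. Assume also that for each ordinal $\zeta$ there are a model of $T$ and tuples $\langle\bar a_s\mid s<\zeta\rangle$ in it such that, for all $s<t$, some expansion satisfies $\varphi_1(\bar a_s,\bar a_t)$ and some expansion satisfies $\varphi_2(\bar a_t,\bar a_s)$. Then $I(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$.
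\end{fact}

\begin{theorem}\label{many}
If weak uniqueness fails, then $I(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$.
\end{theorem}

\begin{proof}
Let $M_0,M_1,M_2,P,P'$ be a counterexample, and let $\chi=|M_1|+|M_2|+|T|$. Each of $\bar x=\bar x_1\bar x_2$ and $\bar y=\bar y_1\bar y_2$ stands for an enumeration of a copy of $M_1$ followed by one of $M_2$.

The formula $\varphi_1$ says that $\chi$ new constants enumerate a copy of $P$, with $\bar x_1,\bar y_2$ in the roles of $M_1,M_2$. The formula $\varphi_2$ says that other constants enumerate such a copy of $P'$, and that the whole model is an $\{M_1,M_2\}$-extension of it. To express this, use two unary predicates to index the copies of $M_1$ and $M_2$, and $\chi$ unary functions to enumerate them. The independence of finitely many copies together with $P'$ is given by a complete type, and $\ell$-atomicity is expressible in $L_{\chi^+,\omega}$. By the choice of $P$ and $P'$, the set $T\cup\{\varphi_1,\varphi_2\}$ has no model.

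Given $\zeta$, take independent copies $M_1^s,M_2^s$ over $M_0$, for $s<\zeta$, and let $\bar a_s$ enumerate $M_1^s,M_2^s$. Over $M_1^s\cup M_2^t$ place a copy $P^{st}$ of $P$ if $s<t$, and of $P'$ otherwise. By Lemma \ref{grid} and existence, some amalgam $N$ of all the $M_i^s$ contains all the $P^{st}$. Each $P^{st}$ is independent from the remaining copies. So $N$ is an $\{M_1,M_2\}$-extension of $P^{st}$, by Corollary \ref{refine}. Now apply Fact \ref{order}.
\end{proof}

\section{Cancellation}

\begin{convention}
Until Theorem \ref{maingap}, we assume in addition that $T$ satisfies $(*)$ and has weak uniqueness.
\end{convention}

\begin{definition}
A set $A$ is \emph{trivial over} a model $M$ if $\tp(A/M)$ is orthogonal to every nontrivial regular type.
\end{definition}

This property passes to subsets, nonforking extensions, unions of independent families, and dominated sets. In particular, an amalgam of trivial extensions is trivial. The next lemma is our only use of $(*)$.

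\begin{lemma}\label{discard}
Let $P$ be a model $\ell$-atomic over a skeleton $A$. Suppose that $A\subseteq K\prec K'$, that $P\prec K'$, and that $K'$ is trivial over $K$. Then $P\subseteq K$.
\end{lemma}

\begin{proof}
The set $D=P\cap K$ is algebraically closed and $\ell$-atomic over $A$. By minimality it is enough to show that $D$ is a model. If it is not, take $Y\subseteq X$ from Theorem \ref{space}, with $G$ acting on $X$. Choose $c\in Y(P)$ and $c_0\in Y(K)$, and then $g\in G(K')$ with $c=gc_0$.

If $g\notin K$, then $\tp(g/K)$ is nonorthogonal to a regular type. This type is nontrivial by $(*)$, which is impossible as $K'$ is trivial over $K$. So $g\in K$. Hence $c\in D$, contrary to the choice of $Y$.
\end{proof}

\begin{lemma}\label{move}
Let $M_0\leq_\U S$, and let $S^+$ be an amalgam over $M_0$ of $S$ and copies $\langle U_j\mid j<\zeta\rangle$ of members of $\U$. Let $S\prec K$. Suppose that $U'_j\prec K$ is a copy of $U_j$, and that $S$ and the $U'_j$ are independent over $M_0$. Then there is an embedding of $S^+$ into a $\U$-extension of $K$ which fixes $S$ pointwise and sends each $U_j$ onto $U'_j$.
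\end{lemma}

\begin{proof}
Resolve $S^+$ as $\langle S_j\mid j\leq\zeta\rangle$, with $S_0=S$. We build a continuous $\leq_\U$-chain $\langle K_j\rangle$ starting from $K$, and increasing embeddings $\sigma_j\colon S_j\to K_j$ starting from the identity.

Given $\sigma_j$, put $V=\sigma_j(S_j)$. It is an amalgam of $S$ and the $U'_i$ for $i<j$. So $M_0\leq_\U V$ and $V\ind_{M_0}U'_j$. Hence $\sigma_j$ extends to an isomorphism of $S_{j+1}$ onto an amalgam $P$ of $V$ and $U'_j$, sending $U_j$ to $U'_j$. Let $P'\prec K_j$ be another amalgam of $V$ and $U'_j$. By weak uniqueness and Lemma \ref{ext}(3), $P$ embeds over $V\cup U'_j$ into a $\U$-extension of $P'$. By Lemma \ref{ext}(2), that extension embeds over $P'$ into a $\U$-extension $K_{j+1}$ of $K_j$. The composite map is $\sigma_{j+1}$.
\end{proof}

\begin{theorem}[Cancellation]\label{cancel}
Let $\rho\geq|T|$. Let $M_1,M_2\prec N$ be models of size at most $\rho$, independent over a common submodel $M_0$. Suppose that each of $M_1,M_2$ either is trivial over $M_0$ or has $\rho^+$ independent copies over $M_0$ in $N$. Then every amalgam $P$ of $M_1$ and $M_2$ embeds into $N$ over $M_1\cup M_2$.
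\end{theorem}

\begin{proof}
Let $\U=\{M_1,M_2\}$. Choose in $N$ an independent family $\F$ over $M_0$ consisting of $M_1$, $M_2$, and $\rho^+$ further copies of each $M_i$ that is not trivial over $M_0$. Let $H\prec N$ be an amalgam of $\F$. We construct embeddings $f_k$ of $P$ over $M_1\cup M_2$, for $k<\omega$, each into some $\U$-extension of $H$. For every $c\in P$ they will satisfy:
\begin{enumerate}
\item if $f_k(c)\in H$, then $f_{k+1}(c)=f_k(c)$;
\item if $f_k(c)\notin H$, then $\rk(f_{k+1}(c)/H)<\rk(f_k(c)/H)$.
\end{enumerate}
This is enough. Each sequence $f_k(c)$ is then eventually constant with value in $H$, and the pointwise limit is an elementary map.

The model $H$ contains an amalgam of $M_1$ and $M_2$. So weak uniqueness and Lemma \ref{ext}(2) provide $f_0$.

Suppose $f_k(P)\subseteq K'$, where $K'$ is an amalgam of $H$ and a family of copies of $M_1,M_2$. Let $\E$ consist of those copies that are not trivial over $M_0$, and let $K\prec K'$ be an amalgam of $H$ and $\E$. By Corollary \ref{refine}, $K'$ is an amalgam of $K$ and the trivial copies, so it is trivial over $K$. By Lemma \ref{discard}, $f_k(P)\subseteq K$.

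An $\ell$-isolated type is implied by $|T|$ formulas, and $|P|\leq\rho$. Closing off under the parameters of these formulas, we find subfamilies $\F_0\subseteq\F$ and $\E_0\subseteq\E$, and models $S\prec H$ and $S^+\prec K$, all of size at most $\rho$, such that:
\begin{itemize}
\item $\F_0$ contains $M_1$ and $M_2$, and $S$ is an amalgam of $\F_0$;
\item $S^+$ is an amalgam of $S$ and $\E_0$, and $f_k(P)\subseteq S^+$.
\end{itemize}
Let $E=\bigcup\E_0$. Then $E\ind_SH$, and $E$ dominates $S^+$ over $S$. So $S^+\ind_SH$, and in particular $S^+\cap H=S$.

There are enough copies left in $\F\setminus\F_0$ to apply Lemma \ref{move}. It gives an embedding $\sigma$ of $S^+$ into a $\U$-extension of $H$ which fixes $S$ and satisfies $\sigma(E)\subseteq H$. Put $f_{k+1}=\sigma\circ f_k$. Then (1) holds. If $d=f_k(c)\notin H$, then $d$ forks with $E$ over $S$, by domination. Therefore
\[
\rk(\sigma(d)/H)\leq\rk(d/SE)<\rk(d/S)=\rk(d/H),
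\]
which is (2).
\end{proof}

\begin{corollary}\label{trivialunique}
Any two amalgams of an independent family of trivial extensions of $M$ are isomorphic over the family.
\end{corollary}

\begin{proof}
Resolve the first amalgam. All the models in the chain are trivial over $M$, so Theorem \ref{cancel} embeds them one after another into the second amalgam. The resulting embedding is onto, by minimality.
\end{proof}

We also need to cancel along a chain whose early steps have few copies compared with the size of its union. Fix $\rho\geq|T|$, and write $\|K\|=|K|+\rho$.

\begin{definition}
A continuous chain $\langle K_j\mid j\leq\zeta\rangle$ of submodels of $N$ is \emph{abundant in $N$} if each $K_{j+1}$ has $\|K_{j+1}\|^+$ independent copies over $K_j$ in $N$. Steps with $K_{j+1}=K_j$ are allowed.
\end{definition}

\begin{lemma}\label{chain}
Let $\langle K_j\mid j\leq\zeta\rangle$ be abundant in $N$. Let $K_0\prec U\prec N$, with $|U|\leq\rho$ and $U\ind_{K_0}K_\zeta$. Suppose that $U$ has $\kappa>\|K_\zeta\|$ independent copies over $K_0$ in $N$. Then every amalgam $P$ of $K_\zeta$ and $U$ embeds into $N$ over $K_\zeta\cup U$, and has $\kappa$ independent copies over $K_\zeta$ in $N$.
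\end{lemma}

\begin{proof}
We use induction on $\zeta$. The second assertion follows from the first: apply it to $\kappa$ copies of $U$ that are independent together with $K_\zeta$, and use Fact \ref{atomic}(4).

Choose a continuous chain $\langle P_j\mid j\leq\zeta\rangle$ in $P$ such that $P_0=U$ and $P_{j+1}$ is an amalgam of $P_j$ and $K_{j+1}$ over $K_j$. This is possible because, inductively, $P_j$ is an amalgam of $K_j$ and $U$, so that $P_j\ind_{K_j}K_\zeta$. By minimality $P_\zeta=P$.

We build increasing embeddings $g_j\colon P_j\to N$ over $K_j\cup U$, taking unions at limits. Given $g_j$, the models $g_j(P_j)$ and $K_{j+1}$ are independent over $K_j$, and they have size at most $\|K_{j+1}\|$. The first has $\kappa$ independent copies over $K_j$, by the induction hypothesis. The second has $\|K_{j+1}\|^+$, by abundance. Theorem \ref{cancel} gives $g_{j+1}$.
\end{proof}

\section{Flat extensions}

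\begin{definition}
A model $R\supseteq M$ is \emph{flat over $M$} if it is dominated over $M$ by an independent set $I\subseteq R$ of flat tuples. We call $I$ a \emph{basis}. Its \emph{classes} are its equivalence classes under nonorthogonality of types.
\end{definition}

By Lemma \ref{min}, $R$ is then $\ell$-atomic and minimal over $M\cup I$.

Over an a-model, a flat tuple is domination-equivalent to a realization of a regular type. So, after a nonforking extension of the base, we may argue with independent sets of flat tuples as in a pregeometry. For instance, if $J$ and $J'$ are such sets and each member of $J$ forks with $J'$, then $J'$ dominates $J$.

A given basis may contain tuples whose models have few copies. The next lemma uses nontriviality to remove them.

\begin{lemma}[Change of basis]\label{core}
Let $\rho\geq\mu$ and $|M|\leq\rho$. Let $R$ be flat over $M$, with a basis $I$ that has at most $\rho$ classes, each of size at most $\rho$ or greater than $2^\rho$. Then there is $C$ with $M\prec C\prec R$ and $|C|\leq\rho$ such that $R$ is an amalgam over $C$ of models of size at most $\rho$, each of which has more than $2^\rho$ independent copies over $C$ in $R$.
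\end{lemma}

\begin{proof}
For each class, fix a regular type $p$ nonorthogonal to its members. Choose $r_p\in S(R)$ nonorthogonal to $p$ of least rank, and $Q_p\in r_p$ of that rank. By closing off, find $I_0\subseteq I$ of size at most $\rho$ containing the classes of size at most $\rho$, and $C\prec R$ which is $\ell$-atomic over $M\cup I_0$, such that each $Q_p$ is over $C$. Then $r_p$ does not fork over $C$. By Corollary \ref{refine}, $J=I\setminus I_0$ is a basis of $R$ over $C$.

\begin{claim}
If $a\neq b$ belong to the same class of $J$, there is $d\in R$, flat over $C$, which forks with $ab$ over $C$ and is independent over $C$ from each of $J\setminus\{a\}$ and $J\setminus\{b\}$.
\end{claim}

Let $p$ correspond to the class, and let $C^*\supseteq C$ be an a-model with $C^*\ind_CR$. Since $p$ is nontrivial, its pregeometry over $C^*$ has a third point on the line determined by $a$ and $b$. The type $r_p$ dominates $p$. So there is a realization $d_0$ of $Q_p$ such that $a$ forks with $bd_0$ over $C^*$, and $b$ forks with $ad_0$ over $C^*$.

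The types of $a$ and $b$ over $C^*$ are definable over $C$. Hence there are $e\in C^*$ and a formula $\chi(a,b,y,e)$ over $Cabe$, true of $d_0$, with the following property: for all $d'$ and $e'$, if $\models\chi(a,b,d',e')$, then $a$ forks with $bd'e'$ and $b$ forks with $ad'e'$ over $C$. The type $\tp(e/R)$ is finitely satisfiable in $C$. So $Q_p(y)\wedge\chi(a,b,y,e')$ is consistent for some $e'\in C$. Let $d\in R$ realize it.

Put $J_a=J\setminus\{a\}$. Then $a$ forks with $d$ over $CJ_a$, so $\stp(d/CJ_a)$ is nonorthogonal to $p$. By the choice of $r_p$, its rank is at least $\rk(Q_p)$. Thus $d\ind_CJ_a$, and likewise $d\ind_CJ\setminus\{b\}$. Let $C_a\prec R$ be $\ell$-atomic over $CJ_a$. Then $d\ind_CC_a$, and $a$ dominates $R$ over $C_a$, by Corollary \ref{refine}. So $d$ has weight one and is nonorthogonal to $p$. This proves the claim.

Call a flat tuple $w\in R$ \emph{common} if some submodel of $R$ which is $\ell$-atomic over $Cw$ has more than $2^\rho$ independent copies over $C$ in $R$. There are at most $2^\rho$ isomorphism types of such models over $C$. So an independent set of flat tuples has at most $2^\rho$ members that are not common.

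Let $J'$ be a maximal independent set of common tuples. We show that each $a\in J$ forks with $J'$ over $C$. Choose $(2^\rho)^+$ distinct common $b_k\in J\setminus\{a\}$ in the class of $a$. Let $d_k$ be given by the claim for $a$ and $b_k$. In the pregeometry, $d_k$ lies on the line through $a$ and $b_k$ and differs from $a$. So the $d_k$ are independent, and some $d_k$ is common. For this $k$, both $b_k$ and $d_k$ fork with $J'$. They are independent of each other, and $a$ forks with the pair. Hence $a$ forks with $J'$.

So $J'$ dominates $J$, and it is a basis of $R$ over $C$. By Corollary \ref{refine}, $R$ is an amalgam of the models that witness that the members of $J'$ are common.
\end{proof}

\begin{definition}
$(R,M)$ is a \emph{flat pair} if $|M|\leq\mu$ and $R$ is flat over $M$. A pair $(R',M')$ is a \emph{successor} of $(R,M)$ if $M\prec M'$, $|M'|\leq\mu$, and $R'$ is an amalgam over $M$ of $R$ and a model $R^1$ which is flat over $M'$ and trivial over $M$.
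\end{definition}

A successor is again a flat pair: the bases of $R$ and $R^1$ together form a basis of $R'$ over $M'$. Put $\theta=\beth_{\mu^+}(\mu)$.

\begin{theorem}\label{count}
The successors of size at most $\aleph_\alpha$ of a flat pair $(R,M)$ fall into at most $(\aleph_0+|\alpha|)^\theta$ isomorphism types of pairs over $R$. The same bound holds for the number of isomorphism types of flat pairs of size at most $\aleph_\alpha$.
\end{theorem}

\begin{proof}
Every flat pair $(R,M)$ is a successor of $(M,M)$, and there are at most $2^\mu$ isomorphism types of $M$. So the second assertion follows from the first.

Fix a basis $I$ of $R$. Let $(R',M')$ be a successor, witnessed by $R^1$ with basis $I^1$. Since $T$ is $\mu$-stable, $I$ and $I^1$ have at most $\mu$ classes. So there is $\rho=\beth_\xi(\mu)$, with $\xi<\mu^+$, such that no class has size in the interval $(\rho,2^\rho]$.

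By Lemma \ref{core}, $R$ is an amalgam of a family $\E$ over a model $C$. We fix $C$ and $\E$ in advance for each possible $\rho$, independently of $R'$. Inside $R'$, take an amalgam $M''$ of $C$ and $M'$ over $M$, and then an amalgam $R^2$ of $M''$ and $R^1$ over $M'$. The model $R^2$ is flat over $M''$ with basis $I^1$. It is trivial over $C$, and $R^2\ind_CR$. By Corollary \ref{refine}, $R'$ is an amalgam of $R$ and $R^2$ over $C$. Applying Lemma \ref{core} to $R^2$ over $M''$, we obtain $C'$ and $\E'$. Then $R'$ is $\ell$-atomic over the skeleton
\[
A=R\cup C'\cup\textstyle\bigcup\E' .
\]

We record the cardinal $\rho$, the isomorphism type of $(C',M')$ over $C$, and the number of members of $\E'$ of each isomorphism type over $C'$. There are at most $(\aleph_0+|\alpha|)^\theta$ records. Suppose another successor has the same record. By independence and stationarity, we can move it over $R$ so that it has the same $C'$, $M'$ and $\E'$. Call the resulting model $N$. It is $\ell$-atomic over $A$, so by minimality it is enough to embed $R'$ into $N$ over $A$.

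Enumerate $\E\cup\E'$ as $\langle U_j\mid j<\zeta\rangle$ in such a way that $U_j$ has $\kappa_j=(|j|+\rho)^+$ independent copies. These copies are over $C$ in $R$ if $U_j\in\E$, and over $C'$ in $N$ if $U_j\in\E'$. To do this, well-order each isomorphism class by its cardinal, and list the models first by position and then by class. If $U_j$ has position $\xi$, then $|j|\leq|\xi|+2^\rho$. The class of $U_j$ has more than $|\xi|$ members, and $U_j$ has more than $2^\rho$ independent copies, as required.

Resolve $R$ as $\langle R_j\mid j\leq\zeta\rangle$, starting from $C$ and adding $U_j$ at step $j$ when $U_j\in\E$. By induction on $j$, Lemma \ref{chain} shows that $R_{j+1}$ has $\kappa_j$ independent copies over $R_j$ in $R$; in particular the chain is abundant.

Next define a continuous chain $\langle K_j\mid j\leq\zeta\rangle$ in $R'$, with $K_0=C'$:
\begin{itemize}
\item if $U_j\in\E$, let $K_{j+1}$ be an amalgam of $K_j$ and $R_{j+1}$ over $R_j$;
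\item if $U_j\in\E'$, let $K_{j+1}$ be an amalgam of $K_j$ and $U_j$ over $C'$.
\end{itemize}
Inductively, $K_j$ is $\ell$-atomic over
\[
A_j=R_j\cup C'\cup\textstyle\bigcup\{U_i\in\E'\mid i<j\}.
\]
This gives the independence needed at step $j$. It also shows that $K_j$ is trivial over $R_j$, and that $|K_j|\leq|j|+\rho$. By minimality $K_\zeta=R'$.

Finally we build increasing embeddings $g_j\colon K_j\to N$ over $A_j$ whose images form an abundant chain in $N$. Start with the identity and take unions at limits.

If $U_j\in\E'$, Lemma \ref{chain} gives $g_{j+1}$, together with $\kappa_j$ independent copies of its image over $g_j(K_j)$.

If $U_j\in\E$, apply Theorem \ref{cancel} over $R_j$ to the trivial extension $g_j(K_j)$ and to $R_{j+1}$. This gives $g_{j+1}$. Now take $\kappa_j$ copies of $R_{j+1}$ that are independent over $R_j$ together with $g_j(K_j)$, and apply the same theorem to each of them. This gives $\kappa_j$ independent copies of $g_{j+1}(K_{j+1})$ over $g_j(K_j)$.

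The map $g_\zeta$ embeds $R'$ into $N$ over $A$.
\end{proof}

\section{The main gap}

We now use the decomposition theorem of Shelah and Buechler, which holds in languages of any size.

\begin{fact}[{\cite[Theorem C and \S5]{ShBu}}]\label{SB}
Every model $N$ of a superstable NDOP theory is minimal over an independent tree $\langle M_\eta\rangle$ of submodels of size at most $\mu$, with tuples $a_\eta\in M_\eta$ for $\eta\neq\langle\rangle$, such that:
\begin{enumerate}
\item $p_\eta=\tp(a_\eta/M_{\eta^-})$ is regular, and $a_\eta$ dominates $M_\eta$ over $M_{\eta^-}$;
\item $p_\eta$ is orthogonal to $M_{\eta^{--}}$ whenever $\eta^{--}$ exists.
\end{enumerate}
\end{fact}

We recall three consequences. Let $A_\eta$ be the union of the nodes extending $\eta$.

First, $a_\eta$ dominates $A_\eta$ over $M_{\eta^-}$, since $\tp(A_\eta/M_\eta)$ is orthogonal to $M_{\eta^-}$.

Second, if $\nu^-=\eta\neq\langle\rangle$, then $p_\nu$ has smaller depth than $p_\eta$. To see this, take an a-model $M^*\supseteq M_{\eta^-}$ independent from $M_\eta$ over $M_{\eta^-}$. Then $p_\nu\perp M^*$, and by domination $p_\nu$ is based on a model a-prime over $M^*a_\eta$. As $T$ is shallow, its depth is less than $\mu^+$ \cite[X \S4]{Shc}. So the tree is well-founded, of rank at most some $\gamma<\mu^+$ that depends only on $T$.

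Third, if $p_\eta$ is nontrivial, then $\eta$ is a leaf, by Fact \ref{reg}(4).

\begin{definition}
For a flat pair $(R,M)$, define $\K_\beta(R,M)$ by induction on $\beta$. Its members are the amalgams over $R$ of independent, possibly empty, families of models $N_i$, where each $N_i$ is trivial over $R$ and belongs to $\K_{\beta_i}(R_i,M_i)$ for some $\beta_i<\beta$ and some successor $(R_i,M_i)$ of $(R,M)$.
\end{definition}

\begin{lemma}\label{member}
Every model $N$ belongs to $\K_\gamma(R,M)$ for some flat pair $(R,M)$.
\end{lemma}

\begin{proof}
Take a tree as in Fact \ref{SB}. Let $J$ be the subtree consisting of the root and the $\eta$ with $p_\eta$ trivial. All models below are chosen inside $N$.

For $\eta\in J$, let $R^1_\eta$ be an amalgam over $M_\eta$ of the $M_\nu$ with $\nu^-=\eta$ and $\nu\notin J$. It is flat over $M_\eta$. If $\eta\neq\langle\rangle$, it is also trivial over $M_{\eta^-}$, being dominated by $a_\eta$. Put $R_{\langle\rangle}=R^1_{\langle\rangle}$. Going up the tree, let $R_\eta$ be an amalgam of $R_{\eta^-}$ and $R^1_\eta$ over $M_{\eta^-}$.

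Inductively, $R_\eta$ is $\ell$-atomic over the union of the nodes $M_\nu$ such that $\nu$ is an initial segment of $\eta$, or is a successor outside $J$ of such a segment. So $R_\eta$ and the sets $A_\nu$, for $\nu\in J$ with $\nu^-=\eta$, are independent over $M_\eta$. This justifies the next step of the construction, and shows that $(R_\nu,M_\nu)$ is a successor of $(R_\eta,M_\eta)$ for these $\nu$.

Now we use induction on the rank $\beta$ of $\eta$ in $J$ to find $N_\eta\in\K_\beta(R_\eta,M_\eta)$ which is $\ell$-atomic over $R_\eta\cup A_\eta$. Let $\nu\in J$ with $\nu^-=\eta$. By Fact \ref{atomic}, $R_\nu$ is $\ell$-atomic over $R_\eta\cup A_\nu$, and hence so is $N_\nu$. It follows that these models $N_\nu$ are independent over $R_\eta$, and that each is trivial over $R_\eta$. Let $N_\eta$ be an amalgam of them over $R_\eta$. It is as required.

The model $N_{\langle\rangle}$ contains every node of the tree, so it equals $N$.
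\end{proof}

We now drop our standing assumptions on $T$.

\begin{theorem}[Main Gap]\label{maingap}
Let $T$ be a complete theory which, if superstable, satisfies $(*)$. Let $\delta=(2^{|T|})^+$. If $T$ is superstable, has NDOP, is shallow and has weak uniqueness, then
\[
I(\aleph_\alpha,T)\leq\beth_{\delta+\delta}(\aleph_0+|\alpha|)\quad\text{for all }\alpha .
\]
Otherwise $I(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$.
\end{theorem}

\begin{proof}
The last assertion is Fact \ref{known} together with Theorem \ref{many}.

For the first we may assume $\aleph_\alpha\geq|T|$. Put $\chi=|\alpha|+\theta$. We show by induction on $\beta\leq\gamma$ that, for each flat pair $(R,M)$, the members of $\K_\beta(R,M)$ of size at most $\aleph_\alpha$ have at most $\beth_{\beta+1}(\chi)$ isomorphism types over $R$.

For $\beta=0$ there is only $R$. Let $\beta>0$. By Theorem \ref{count} there are at most $2^\chi$ successors up to isomorphism over $R$. So, by the induction hypothesis, the models $N_i$ in the definition of $\K_\beta(R,M)$ have at most $\beth_\beta(\chi)$ isomorphism types over $R$. By Corollary \ref{trivialunique}, their amalgam is determined over $R$ by the number of times each type occurs. There are at most $\chi$ possible values for each of these numbers. This leaves at most $\beth_{\beta+1}(\chi)$ possibilities.

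By Lemma \ref{member} and Theorem \ref{count}, $I(\aleph_\alpha,T)\leq\beth_{\gamma+1}(\chi)$. Finally, $\gamma<\delta$ and $\chi\leq\beth_\delta(\aleph_0+|\alpha|)$.
\end{proof}

\subsection{Examples}

A superstable theory with no trivial regular types satisfies $(*)$ vacuously. The other two cases of the abstract follow from the next lemma.

\begin{lemma}
Let $T$ be superstable. If every definable group is one-based or has finite $U$-rank, then $T$ satisfies $(*)$.
\end{lemma}

\begin{proof}
Suppose that some stationary type in a definable group $G$ is nonorthogonal to a trivial regular type. Choose such a type $q$ of least $U$-rank. We may take it to be over an a-model $M$ containing the parameters of $G$. By Fact \ref{reg}(1), $q$ is regular, and so it is trivial. Let $g_1,g_2,\dots$ be independent realizations of $q$. By triviality, an element that forks with $g_1,\dots,g_n$ over $M$ forks with one of them. We contradict this by finding $w\in\dcl(Mg_1\dots g_n)\setminus M$ which is independent from each $g_i$.

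If $G$ is one-based, then $q$ is the generic type of a left coset of a connected type-definable subgroup \cite{HrPi}. Take $w=g_1^{-1}g_2$.

If $G$ has finite $U$-rank, then $U(g_1\cdots g_k/M)$ is nondecreasing in $k$, so it is constant for $k\geq k_0$. Take $n=2k_0+1$ and $w=g_1\cdots g_n$. For each $i$ there is a block of $k_0$ consecutive factors that omits $g_i$. Over $M$ and the factors outside this block, $w$ is interdefinable with the product of the block. Hence $U(w/Mg_i)=U(w/M)>0$.
\end{proof}

\begin{remark}
Condition $(*)$ can fail. An example is a vector space with a predicate for an infinite linearly independent set. Without $(*)$, the trivial copies in the proof of Theorem \ref{cancel} cannot be discarded. They cannot be handled by Lemma \ref{core} either, since a trivial geometry allows no change of basis. We do not know how to treat this case.
\end{remark}

\end{document}
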